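\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\F{{\mathbb F}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Obstructions to positive curvature from a single isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that for $n\geq 7$ any metric of positive sectional curvature on the complex quadric $Q_n$, the Grassmannian of oriented planes in $\R^{n+2}$, has finite isometry group. Even one isometry of order four which preserves the hyperplane class is impossible. This extends the theorem of Hsiang and Kleiner on $Q_2=S^2\times S^2$ to an infinite family of irreducible symmetric spaces. In each dimension $\geq 300$ we find infinitely many simply connected non-negatively curved manifolds for which a single involution obstructs positive curvature. We also show that $\hat A(M,TM)$ vanishes for every positively curved $Spin$-manifold of dimension $>12$ with a non-trivial Killing field.
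\end{abstract}

\section{Introduction}\label{intro}
No closed simply connected manifold is known which carries a metric of non-negative sectional curvature but none of positive sectional curvature (in the following: positive curvature). In dimension four, however, a single Killing field separates the two conditions. Hsiang and Kleiner \cite{HK} proved that a positively curved metric on $S^2\times S^2$ must have finite isometry group. Their theorem prompted Grove's program of studying positive curvature in the presence of symmetry. Its hypothesis cannot be dropped, since Brendle and Hung \cite{BH} have constructed positively curved metrics on $S^2\times S^2$.

It is natural to ask for which symmetric spaces of higher rank the same statement holds. The proof in \cite{HK} compares angles in a three-dimensional orbit space and does not carry over. For products of spheres the statement is in fact false: Wulle \cite{Wu} found $SU(2)$-invariant metrics of positive curvature on $S^6\times S^6$ and $S^7\times S^7$.

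The manifold $S^2\times S^2$ is also the member $Q_2$ of a second family of symmetric spaces of rank two, the complex quadrics
$$Q_n=\{z_0^2+\ldots +z_{n+1}^2=0\}\subset \C P^{n+1},\qquad Q_n\cong SO(n+2)/(SO(2)\times SO(n)).$$
Our main result is that the theorem of Hsiang and Kleiner extends along this family, and in a stronger form.

\begin{theorem}\label{main theorem}
Let $M$ be a closed positively curved manifold which is homotopy equivalent to $Q_n$, $n\geq 7$. Then no isometry of order four acts trivially on $H^2(M;\Z)\cong \Z$. In particular, the isometry group of $M$ is finite and contains no element of order eight.
\end{theorem}

\noindent
Earlier results on symmetric spaces of large dimension need a torus of higher rank. Kennard \cite{Ke} and Amann and Kennard \cite{AK1} assume that the symmetry rank grows logarithmically with the dimension, and the quadrics are among the spaces not excluded in \cite{Ke}. The work of Kennard, Wiemeler and Wilking \cite{KWW} rules out positively curved metrics of symmetry rank $\geq 7$ on $Q_n$, and Nienhaus \cite{Ni} lowered this to rank $\geq 6$. For finite groups there are classification results of Kennard, Khalili Samani and Searle \cite{KKS}, which concern elementary abelian $2$-groups of large rank.

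Our starting point is Dessai's paper \cite{De1}, in which index theory is played off against the geometry of the fixed point sets of cyclic groups. Dessai showed that the index $\hat A(M,TM)$ of the Dirac operator twisted with the complexified tangent bundle vanishes on a positively curved $Spin$-manifold of dimension $>8$ in two situations: if the symmetry rank is at least two, and if it is one and $M$ is $2$-connected. He expected the first statement to hold with less symmetry. We confirm this in all dimensions but one.

\begin{theorem}\label{index theorem}
Let $M$ be a closed connected positively curved $Spin$-manifold of dimension $>12$ with an effective smooth $S^1$-action. If the elements of order four act by isometries then $\hat A(M,TM)=0$.
\end{theorem}

\noindent
For example, a positively curved $Spin$-manifold of dimension $16$ with a non-trivial Killing field has constant elliptic genus. For results on further coefficients of the elliptic genus under larger symmetry see \cite{De1,We,AK2}.

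Dessai also gave manifolds of positive \emph{Ricci} curvature and positive symmetry rank which have no positively curved metric of positive symmetry rank. The quadrics are examples of this kind with non-negative \emph{sectional} curvature. The next theorem gives many more, in odd dimensions as well, and needs only an involution.

\begin{theorem}\label{many theorem}
In every dimension $n\geq 300$ there are infinitely many homotopy types of closed simply connected manifolds $M$ such that:
\begin{enumerate}
\item $M$ has a metric of non-negative sectional curvature and symmetry rank $\geq (n-5)/2$.
\item No positively curved metric on $M$ has an isometry of order two which acts trivially on $H^2(M;\Z)$.
\end{enumerate}
\end{theorem}

\noindent
The reason for Theorem \ref{main theorem} is easy to see for linear actions. Suppose $\rho\in SO(n+2)$ has order four and eigenvalue $i$ with multiplicity $a$. Then $\rho^2$ fixes a quadric $Q_{2a-2}$, inside which $\rho$ fixes two disjoint copies of $\C P^{a-1}$. For $a\geq 2$ this contradicts Frankel's intersection theorem \cite{Fr}. For $a=1$ the involution $\rho^2$ also fixes $Q_{n-2}$, which contradicts Wilking's connectedness theorem \cite{Wi}.

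The difficulty is that an isometry of an unknown metric need not resemble a linear map, and we do not classify the possible actions. Instead we evaluate at $\rho$ and $\rho^2$ the indices of a Dirac operator twisted with all powers of the hyperplane bundle. Modulo the prime $1-i$ these numbers agree with the values of the Hilbert polynomial. This gives lower bounds for the dimensions of the fixed point sets, and the lower bounds exactly meet the upper bounds coming from curvature. In the case of equality a certain degree must be divisible by $1-i$ but not by $2$, which is impossible for a rational integer. The use of twisted $Spin^c$-indices to compare an action with a linear model goes back to Petrie \cite{Pe} and Hattori \cite{Ha}. Lower bounds for fixed point sets from characteristic numbers go back to Conner and Floyd \cite{CF}; see also \cite{Hau}.

All three theorems assume some symmetry, and we do not decide whether the manifolds in Theorems \ref{main theorem} and \ref{many theorem} admit positive curvature at all. The quadrics $Q_3,\ldots ,Q_6$ remain open, as does dimension $12$ in Theorem \ref{index theorem}. In dimension $8$ that theorem fails for $\H P^2$.

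Sections \ref{geodesic} and \ref{cyclic} collect the geometric and topological tools. In Section \ref{quadrics} we deduce Theorem \ref{main theorem} from a lemma on smooth actions, which is proved in Section \ref{lemma proof}. Theorem \ref{index theorem} is proved in Section \ref{elliptic} and Theorem \ref{many theorem} in Section \ref{versus}.

\section{Totally geodesic submanifolds}\label{geodesic}
All manifolds and submanifolds are smooth and closed. The components of the fixed point set $M^g$ of an isometry $g$ are totally geodesic. Curvature enters our arguments through Synge's theorem and the following two results.

\begin{theorem}[\cite{Fr}]\label{frankel}
Two disjoint connected totally geodesic submanifolds $N_1,N_2$ of a connected positively curved manifold $M$ satisfy $\dim N_1+\dim N_2<\dim M$.
\end{theorem}

\begin{theorem}[\cite{Wi}, Theorem 2.1 and Lemma 2.2]\label{wilking}
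Let $M$ be simply connected and positively curved of dimension $m$, and let $N$ be a connected totally geodesic submanifold of codimension $k>0$.
\begin{enumerate}
\item The inclusion $N\hookrightarrow M$ is $(m-2k+1)$-connected.
\item If $3k\leq m$ there is a class $e\in H^k(M;\Z)$ such that multiplication by $e$ is an isomorphism $H^j(M;\Z)\to H^{j+k}(M;\Z)$ for $k\leq j\leq m-2k$.
\end{enumerate}
\end{theorem}

\noindent
In the second part $N$ is simply connected by the first part, so the orientability required in \cite{Wi} is automatic.

\section{Indices and cyclic actions}\label{cyclic}
In this section no curvature assumption is made.

We begin with Smith theory (see \cite{Br,AP}). Write $b(X):=\dim H^*(X;\F_2)$. This number is at least the sum of the rational Betti numbers. If $g$ is a diffeomorphism of a manifold $M$ whose order is a power of two then
\begin{equation}\label{smith}
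b(M^g)\leq b(M).
\end{equation}
Let $G=\{1,\sigma\}$ act on $M$. The equivariant cohomology $H_G^*(M)$ with coefficients in $\F_2$ is a module over $H^*(BG;\F_2)=\F_2[u]$. By the localization theorem the kernel of
$$H_G^*(M)\to H^*_G(M^\sigma)=H^*(M^\sigma;\F_2)[u]$$
is a torsion module. Moreover, every $\omega\in H^*_G(M)$ of degree less than $\dim M$ satisfies
\begin{equation}\label{localization}
\sum_F\left\langle \frac{\omega|_F}{u^k+w_1(\nu_F)u^{k-1}+\ldots +w_k(\nu_F)},[F]\right\rangle=0.
\end{equation}
Here $F$ runs over the components of $M^\sigma$, and $\nu_F$ is the normal bundle of $F$, of rank $k$.

Next we lift cyclic actions to line bundles and $Spin^c$-structures.

\begin{lemma}\label{lift}
Let $g$ be an isometry of finite order $o$ of a simply connected manifold $M$, and let $L$ be a hermitian line bundle with $g^*c_1(L)=c_1(L)$. Then the action of $\langle g\rangle$ lifts to $L$. If $g$ preserves the orientation, the action also lifts to any $Spin^c$-structure whose determinant bundle is a power $L^n$. The two resulting actions on $L^n$ differ by a character of $\langle g\rangle$.
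\end{lemma}

\begin{proof}
Choose a connection on $L$ with $g$-invariant curvature. Flat bundles over $M$ are trivial, so $g$ has a lift which preserves the connection. The $o$-th power of the lift is a constant in $S^1$, and after rescaling the lift this constant is $1$.

Since $H^2(M;\Z)$ is torsion free, a $Spin^c$-structure is determined by its determinant bundle. Hence $g$ lifts to it. Every map $M\to S^1$ has a square root, so we can arrange that the lift preserves the connection on $L^n$. Now rescale as before. Finally, two lifts to $L^n$ which preserve the connection differ by a constant.
\end{proof}

In this situation let $\dim M=2n$, put $x:=c_1(L)$, and let $D$ be the Dirac operator of the $Spin^c$-structure. Let $F$ be a component of $M^g$. Its codimension is even. Along $F$ the lift of $g$ is a parallel section of the complex Clifford bundle of $\nu_F$ whose component of top degree is non-zero. Thus $\nu_F$ and $F$ are orientable. Let $2d$ be the dimension of $F$, let $\theta_1,\ldots ,\theta_{n-d}\in (0,\pi]$ be the rotation angles of $g$ on $\nu_F$, and let $\zeta_F$ be the scalar by which $g$ acts on $L|_F$. The Lefschetz fixed point formula (\cite{AS}, see also \cite[Chapter 6]{BGV}) has the form
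\begin{equation}\label{lefschetz}
\ind (D\otimes L^j)(g)=\sum_F\zeta_F^{\,j}\,\langle e^{jx}\,{\cal C}_F,[F]\rangle .
\end{equation}
The class ${\cal C}_F\in H^{even}(F;\C)$ does not depend on $j$. We only need its constant term, which is
\begin{equation}\label{constant}
u_F\cdot\prod_{s=1}^{n-d}(1-e^{i\theta_s})^{-1},
\end{equation}
where $\pm u_F$ is an eigenvalue of $g$ on a fibre of the spinor bundle. If $g^4=1$ then $u_F$ is a power of $i$.

Finally we recall what is needed about the elliptic genus, in the notation of \cite{De1}. For an oriented manifold $M$ of dimension $4k$ the normalized elliptic genus $\Phi(M)$ is a polynomial in the modular function $\delta/\sqrt{\epsilon}$. This polynomial is even or odd according to the parity of $k$. In one cusp $\Phi(M)$ has the expansion
$$\Phi_0(M)=q^{-k/2}\big(\hat A(M)-\hat A(M,TM)\,q+\ldots\big).$$
In the other cusp it is the series of twisted signatures $\langle\prod_j x_j\phi(x_j),[M]\rangle$, where the $\pm x_j$ are the formal roots of $M$ and
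$$\phi(y)=\frac{1+e^{-y}}{1-e^{-y}}\prod_{l\geq 1}\frac{(1+q^le^y)(1+q^le^{-y})}{(1-q^le^y)(1-q^le^{-y})}.$$

\begin{theorem}\label{rigidity}
Let $S^1$ act effectively on a connected $Spin$-manifold $M$. Let $\rho\in S^1$ have order four and put $\sigma=\rho^2$.
\begin{enumerate}
\item {\rm \cite{BT}} The twisted signatures above are constant as characters of $S^1$.
\item {\rm \cite{HS}} $\Phi(M)=\Phi(M^\sigma\circ M^\sigma)$, where $M^\sigma\circ M^\sigma$ is the transversal self-intersection. If $\hat A(M,TM)\neq 0$ then all components of $M^\sigma$ have codimension divisible by four, and one has codimension four.
\item {\rm \cite{De2}} If $\hat A(M,TM)\neq 0$ then at some fixed point of $S^1$ the numbers $a$ and $a'$ of rotation angles of $\rho$ equal to $\pi/2$ and $\pi$, respectively, satisfy $a/4+a'/2\leq 1$.
\end{enumerate}
\end{theorem}

\noindent
All three statements are also reviewed in \cite[Section 3]{De1}. The third is the case $o=4$, $r=1$ of the vanishing theorem for cyclic actions stated there.

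\section{Positive curvature and quadrics}\label{quadrics}
Let $M$ be a manifold homotopy equivalent to $Q_n$, $n\geq 7$. Let $x$ generate $H^2(M;\Z)$ and let $L$ be the line bundle with $c_1(L)=x$. For an oriented submanifold $F$ of dimension $2d$ put $\deg F:=\langle x^d,[F]\rangle$. If $\deg F\neq 0$ then $b(F)\geq d+1$. We use the following standard properties of quadrics, all of which are homotopy invariant.
\begin{itemize}
\item[(Q1)] The cohomology of $M$ is torsion free and lies in even degrees. One has $b(M)=n+1$ for odd $n$ and $b(M)=n+2$ for even $n$.
\item[(Q2)] For $0\leq j\leq n$ the class $x^j$ generates $H^{2j}(M;\Z)$ if and only if $2j<n$. We orient $M$ so that $\deg M=2$. If $4$ divides $n$ then $\sign(M)=2$.
\item[(Q3)] $w_2(M)\equiv nx\bmod 2$.
\item[(Q4)] The circle bundle $V$ of $L$ is homotopy equivalent to the Stiefel manifold of orthonormal $2$-frames in $\R^{n+2}$. Hence $b(V)=4$.
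\end{itemize}

Let $\rho$ be a diffeomorphism of order four with $\rho^*x=x$, and put $\sigma:=\rho^2$. By (Q2) $\rho$ preserves the orientation. By (Q3) there is a $Spin^c$-structure with determinant $L^n$. We fix an invariant metric and lift the action of $\langle\rho\rangle$ as in Lemma \ref{lift}.

For $g\in\{\sigma,\rho\}$ and a fourth root of unity $\zeta$ let $M^g_\zeta$ be the part of $M^g$ over which $g$ acts on $L$ by $\zeta$. Its components of maximal dimension will be called its \emph{top components}. If these have dimension $2d$ put $h_\zeta(g):=d+1$. If $M^g_\zeta$ is empty put $h_\zeta(g):=0$. With the notation of (\ref{constant}) let
$$\ell_\zeta(g):=\sum_F u_F\deg F\cdot\prod_s(1-e^{i\theta_s})^{-1},$$
where $F$ runs over the top components of $M^g_\zeta$. We write $\varpi:=1-i$ for the prime of $\Z[i]$ above $2$.

\begin{lemma}[Main lemma]\label{mlemma}
For $g\in\{\sigma,\rho\}$ one has $\sum_\zeta h_\zeta(g)\geq n$. If equality holds then for every $\zeta$ with $M^g_\zeta\neq\emptyset$ the number
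$$\ell_\zeta(g)\cdot\prod_{\eta\neq\zeta}(\zeta-\eta)^{h_\eta(g)}$$
is a Gaussian integer which is not divisible by $\varpi$.
\end{lemma}

\noindent
The proof is given in the next section. For the rest of this section suppose that $M$ is positively curved and that $\rho$ is an isometry. Put $N_\pm:=M^\sigma_{\pm 1}$ and $d_\pm:=h_{\pm1}(\sigma)-1$. The following three claims show that, as far as dimensions are concerned, $\sigma$ looks like a linear involution.

\begin{claim}\label{codim}
If a component of $M^\sigma$ has codimension $2c$ then $3c>n$.
\end{claim}

\begin{proof}
Suppose $3c\leq n$. By (Q2) the class $e\in H^{2c}(M;\Z)$ of Theorem \ref{wilking} is a multiple of $x^c$. Let $2j$ be the smallest even integer $\geq\max(2c,n-2c)$. Then $2j<n$ and $2c\leq 2j\leq 2n-4c$. So $x^j$ generates $H^{2j}(M;\Z)$, and therefore $x^{j+c}$ generates $H^{2j+2c}(M;\Z)$. Since $2j+2c\geq n$ this contradicts (Q2).
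\end{proof}

\begin{claim}\label{dimensions}
$d_+\geq 1$, $d_-\geq 1$ and $d_++d_-=n-2$.
\end{claim}

\begin{proof}
The main lemma gives $d_++d_-\geq n-2$. Since $n\geq 7$, Claim \ref{codim} gives $d_\pm\leq n-3$. Hence $d_\pm\geq 1$. In particular both $N_+$ and $N_-$ are non-empty, and $d_++d_-\leq n-1$ by Theorem \ref{frankel}. It remains to show that $d_++d_-\equiv n\bmod 2$.

At a point of a component of codimension $2c$ the lift of $\sigma$ to the $Spin^c$-structure has the form $\lambda e_1\cdots e_{2c}$, where $\lambda\in S^1$ and $e_1,\ldots ,e_{2c}$ is an orthonormal basis of the normal space. The square of the lift is $1$, so $\lambda^2=(-1)^c$. On the determinant bundle $\sigma$ acts by $\lambda^2$. By Lemma \ref{lift} there is a constant $\kappa$ such that $\lambda^2=\kappa$ on $N_+$ and $\lambda^2=(-1)^n\kappa$ on $N_-$. The congruence follows.
\end{proof}

Thus equality holds in the main lemma for $\sigma$. A top component of $N_\pm$ has $n-d_\pm=d_\mp+2$ rotation angles, all equal to $\pi$. The second part of the lemma therefore says that for each of $N_+$ and $N_-$
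\begin{equation}\label{degree two}
\frac12\sum_{F\ \mathrm{top}}u_F\deg F\ \in\ \Z[i]\setminus\varpi\Z[i].
\end{equation}
In particular some top component has non-zero degree, so $b(N_\pm)\geq d_\pm+1$.

\begin{claim}\label{connected}
$N_+$ and $N_-$ are connected.
\end{claim}

\begin{proof}
Multiplying the lift of $\rho$ to $L$ by $i$ exchanges $N_+$ and $N_-$. So it suffices to treat $N_-$. Suppose it is disconnected.

The restriction $V|_{N_-}$ is the fixed point set of the involution $-\sigma$ on $V$. By (\ref{smith}) and (Q4) we have $b(V|_{N_-})\leq 4$. Each component of $V|_{N_-}$ is a manifold of positive dimension and contributes at least $2$. Hence $N_-$ has exactly two components, and each component $F$ satisfies $b(V|_F)=2$. By the Gysin sequence multiplication by $x$ on $H^*(F;\F_2)$ has one-dimensional cokernel. So $x$ generates this ring, and $\deg F$ is odd. By (\ref{degree two}) neither component can be the only top component. Thus both have dimension $2d_-$, and
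$$b(M)\geq b(N_+)+b(N_-)\geq (d_++1)+2(d_-+1)=n+1+d_- .$$
By (Q1) it follows that $n$ is even, that $d_-=1$, and that both inequalities are equalities. Then $d_+=n-3$, and Claim \ref{codim} forces $n=8$.

In this remaining case $N_-$ consists of two $2$-spheres and $N_+$ is a rational cohomology $\C P^5$. The Lefschetz number of $\sigma$ is $\chi(M^\sigma)=10=\dim H^*(M;\Q)$, so $\sigma$ acts trivially on rational cohomology. The $G$-signature theorem \cite{AS} gives
$$2=\sign(M)=\sign(N_+\circ N_+).$$
The normal bundle of the $4$-manifold $N_+\circ N_+$ in the $Spin$-manifold $M$ is the sum of two copies of an orientable bundle. Hence $N_+\circ N_+$ is $Spin$, and its signature is divisible by $16$ by Rokhlin's theorem. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
We derive a contradiction from the existence of $\rho$. Write $h_\zeta:=h_\zeta(\rho)$. The sets $M^\rho_{1}$ and $M^\rho_{-1}$ are disjoint and totally geodesic in the connected positively curved manifold $N_+$. The same holds for $M^\rho_{i}$ and $M^\rho_{-i}$ in $N_-$. By Theorem \ref{frankel}
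\begin{equation}\label{upper}
h_1+h_{-1}\leq d_++1,\qquad h_i+h_{-i}\leq d_-+1 .
\end{equation}
If one set of a pair is empty the corresponding inequality is trivial. The right-hand sides add up to $n$. Hence equality holds in (\ref{upper}) and in the main lemma for $\rho$.

Suppose $M^\rho_\zeta\neq\emptyset$, say with $\zeta^2=1$; the case $\zeta^2=-1$ is symmetric. Let $F$ be a top component. In the directions tangent to $N_+$ the element $\rho$ has $d_+-(h_\zeta-1)=h_{-\zeta}$ rotation angles, all equal to $\pi$. In the directions normal to $N_+$ it has $n-d_+=d_-+2$ rotation angles, all equal to $\pi/2$. Thus
$$\ell_\zeta(\rho)=2^{-h_{-\zeta}}\,\varpi^{-(d_-+2)}\sum_{F\ \mathrm{top}} u_F\deg F .$$
On the other hand, up to a unit of $\Z[i]$,
$$\prod_{\eta\neq\zeta}(\zeta-\eta)^{h_\eta}=2^{h_{-\zeta}}\,\varpi^{h_i+h_{-i}}=2^{h_{-\zeta}}\,\varpi^{d_-+1}.$$
By the main lemma the sum $\sum u_F\deg F$ is divisible by $\varpi$ exactly once. But the $u_F$ are units, and a non-zero rational integer is divisible by $\varpi$ an even number of times. So at least two top components of $M^\rho_\zeta$ have non-zero degree, and $b(M^\rho_\zeta)\geq 2h_\zeta$. Summing over $\zeta$ and using (\ref{smith}) we get
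$$2n\leq b(M^\rho)\leq b(M)\leq n+2,$$
which is absurd. This proves the first statement.

An infinite isometry group contains a circle and hence an element of order eight. The square of an isometry of order eight has order four and fixes $x$. This proves the second statement.
\end{proof}

\section{Proof of the main lemma}\label{lemma proof}
Let $S$ be the shift operator on sequences, $(Sa)_j=a_{j+1}$. We first consider the ordinary indices
$$I_j:=\ind(D\otimes L^j)=\langle e^{jx}e^{nx/2}\hat{\cal A}(M),[M]\rangle .$$
The class $\hat{\cal A}(M)$ has no term of degree two, and $\deg M=2$. Hence
\begin{align*}
((S-1)^{n-1}I)_j&=\langle (e^x-1)^{n-1}e^{jx}e^{nx/2},[M]\rangle\\
&=2\left(\frac{n-1}2+j+\frac n2\right)=2n+2j-1,
\end{align*}
which is odd.

Now put $a_j:=\ind(D\otimes L^j)(g)$. This is the value at $g$ of a virtual character of $\Z/4\Z$ of dimension $I_j$. Every fourth root of unity is congruent to $1$ modulo $\varpi$. Thus $a_j\in\Z[i]$ and $a_j\equiv I_j\bmod\varpi$. For the same reason any fourth roots of unity $\eta_1,\ldots ,\eta_{n-1}$ satisfy
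\begin{equation}\label{odd}
\big((S-\eta_1)\cdots(S-\eta_{n-1})a\big)_j\equiv((S-1)^{n-1}I)_j\equiv 1\mod\varpi .
\end{equation}

Write $h_\zeta=h_\zeta(g)$ and $\ell_\zeta=\ell_\zeta(g)$. By (\ref{lefschetz}) we have $a_j=\sum_\zeta\zeta^jP_\zeta(j)$. Here $P_\zeta=0$ if $h_\zeta=0$, and otherwise, by (\ref{constant}), $P_\zeta$ is a polynomial of the form
$$P_\zeta(j)=\ell_\zeta\,\frac{j^{h_\zeta-1}}{(h_\zeta-1)!}+\text{terms of lower degree}.$$
The operator $S-\zeta$ sends $\zeta^jP(j)$ to $\zeta^{j+1}(P(j+1)-P(j))$. Therefore $\prod_\zeta(S-\zeta)^{h_\zeta}$ annihilates $a$. By (\ref{odd}) no product of $n-1$ or fewer such factors annihilates $a$. This shows $\sum_\zeta h_\zeta\geq n$.

Suppose that $\sum_\zeta h_\zeta=n$ and $h_\zeta>0$. Omit one factor $S-\zeta$ from the product. The remaining $n-1$ factors annihilate the terms $\eta^jP_\eta(j)$ with $\eta\neq\zeta$. So they send $a$ to the sequence
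$$\zeta^{\,j+h_\zeta-1}\cdot\ell_\zeta\cdot\prod_{\eta\neq\zeta}(\zeta-\eta)^{h_\eta}.$$
By (\ref{odd}) its terms are Gaussian integers congruent to $1$ modulo $\varpi$. This proves Lemma \ref{mlemma}.\qed

\section{Circle actions and the elliptic genus}\label{elliptic}
In Dessai's proof for $2$-connected manifolds \cite[Section 4]{De1} the connectivity serves to eliminate classes of degree two. We show that all products of such classes vanish automatically, and that this is enough.

\begin{lemma}\label{products}
Let $M$ be simply connected and positively curved of dimension $n=4k\geq 16$. Let $\sigma$ be an isometric involution whose fixed point set consists of a component $X$ of codimension four and a finite, possibly empty, set $P$. Then $H^6(M;\F_2)=0$. Moreover, in the rational cohomology of $M$ and of $X$ the product of any two classes of degree two vanishes.
\end{lemma}

\begin{proof}
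By Theorem \ref{wilking} the inclusion $X\hookrightarrow M$ is $(n-7)$-connected. So is the induced map of Borel constructions for $G=\{1,\sigma\}$. Hence restriction to $X$ is an isomorphism in degrees $\leq n-8$, in ordinary and in equivariant cohomology.

Let $a\in H^6(X;\F_2)$ and $a'\in H^{n-10}(X;\F_2)$. Regard them as elements of $H^*(X;\F_2)[u]$ and extend them to classes $\tilde a,\tilde a'\in H_G^*(M)$. At a point $p\in P$ these restrict to $a_pu^6$ and $a'_pu^{n-10}$ with $a_p,a'_p\in\F_2$. Formula (\ref{localization}) for the class $\tilde a\tilde a'$, of degree $n-4$, gives
$$\langle aa',[X]\rangle=\sum_{p\in P}a_pa'_p .$$
Next apply (\ref{localization}) to $\tilde a\cdot Sq^2\tilde a'$, which has degree $n-2$. Its restriction to $X$ is $a\cdot Sq^2a'\in H^{n-2}(X;\F_2)=0$. Since $n-10\equiv 2\bmod 4$ we have $Sq^2u^{n-10}=u^{n-8}$. So its restriction to $p$ is $a_pa'_pu^{n-2}$, and we obtain $\sum_pa_pa'_p=0$.

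Thus $\langle aa',[X]\rangle=0$ for all $a'$, and $a=0$ by Poincar\'e duality. This shows $H^6(M;\F_2)=0$, and hence $H^6(M;\Q)=0$.

Let $e\in H^4(M;\Z)$ be the class of Theorem \ref{wilking} and let $y,y'\in H^2(M;\Q)$. Then $ey=0$, so $e\cdot yy'=0$. Multiplication by $e$ is injective in degree four, so $yy'=0$. The same follows for $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index theorem}]
Apart from the use of Lemma \ref{products} we follow \cite{De1}. Suppose $\hat A(M,TM)\neq 0$. Then $\dim M=4k\geq 16$, and $M$ is simply connected by Synge's theorem. The series $\Phi_0(M)$ has a pole, so $\Phi(M)$ is not constant.

Let $\rho\in S^1$ have order four and put $\sigma=\rho^2$. By Theorem \ref{rigidity}(2) and Theorem \ref{frankel} we have $M^\sigma=X\sqcup P$ as in Lemma \ref{products}. At a point of $P$ all $2k\geq 8$ rotation angles of $\rho$ equal $\pi/2$. So the fixed point provided by Theorem \ref{rigidity}(3) lies in $X$. There $a=2$, and hence $a'\leq 1$. Thus either $X^\rho$ has a component of codimension two in $X$, or $X^\rho=X$.

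In the first case Theorem \ref{wilking}, applied to $X$, shows that every class in $H^4(X;\Z)$ is a product of two classes of degree two. By Lemma \ref{products} we get $H^4(X;\Q)=0$. So the Euler class of $\nu_X$ vanishes rationally, and all Pontrjagin numbers of $X\circ X$ vanish. Theorem \ref{rigidity}(2) gives $\Phi(M)=0$, a contradiction.

In the second case $\rho$ defines a complex structure on $\nu_X$. Let $y_1,y_2$ be the Chern roots and $c_1,c_2$ the Chern classes of $\nu_X$, orient $X$ accordingly, and put $z:=\pi i/2$. By Theorem \ref{rigidity}(1) and the Lefschetz fixed point formula at $\rho$
$$\Phi(M)=\Big\langle\prod_jx_j\phi(x_j)\cdot\phi(y_1+z)\phi(y_2+z),[X]\Big\rangle+\sum_{p\in P}\pm\,\phi(z)^{2k},$$
where the $\pm x_j$ are the formal roots of $X$. The function $\phi$ is odd and satisfies $\phi(y+\pi i)=1/\phi(y)$. Hence $\phi(y+z)\phi(-y+z)=-1$. It follows that each point of $P$ contributes $\pm1$, and that $\phi(y_1+z)\phi(y_2+z)+1$ is a power series in $c_1,c_2$ which is divisible by $c_1$.

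Odd powers of $c_1$ do not contribute, because $\dim X$ and the degrees of the other classes involved are divisible by four. Positive even powers vanish by Lemma \ref{products}. Therefore $\Phi(M)+\Phi(X)$ is a constant. One of the polynomials $\Phi(M)$ and $\Phi(X)$ is even and the other is odd, so both are constant. This is again a contradiction.
\end{proof}

\section{Non-negative versus positive curvature}\label{versus}
In this section we prove Theorem \ref{many theorem}. We construct manifolds whose cohomology forces every involution as in the theorem to fix a submanifold of more than half the dimension. As in Puppe's work on asymmetric manifolds \cite{Pu}, we view equivariant cohomology as a deformation of the cohomology ring.

Let $A=(a_{ij})$ be a strictly lower triangular integral $m\times m$ matrix. The torus $T^m$ acts freely and isometrically on $(S^3)^m\subset(\C^2)^m$, where the action on the $i$-th factor is
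$$(z_i,w_i)\mapsto\Big(t_iz_i,\ t_i\prod_{j<i}t_j^{a_{ij}}\,w_i\Big).$$
The quotient $B(A)$ is an iterated $\C P^1$-bundle, called a Bott manifold. It is simply connected and has an effective isometric $T^m$-action. It is non-negatively curved by O'Neill's formula. Its cohomology ring is
$$\Z[x_1,\ldots ,x_m]/\big(x_i(x_i+\alpha_i)\big),\qquad\alpha_i:=\sum_{j<i}a_{ij}x_j,$$
and the square-free monomials form a basis.

For odd dimensions we also use the simply connected symmetric space $W=SU(3)/SO(3)$ of dimension five. Its cohomology with coefficients in $\F_2$ has the basis $1$, $w_2$, $w_3=Sq^1w_2$, $w_2w_3=Sq^2w_3$. Over fields of other characteristic it is a homology sphere.

\begin{lemma}\label{relations}
Suppose $\alpha_1,\ldots ,\alpha_m$ are pairwise distinct modulo $2$. Let $M$ be $B(A)$ or $B(A)\times W$, and let $G=\{1,\sigma\}$ act smoothly on $M$ and trivially on $H^2(M;\Z)$. Then $H_G^*(M)$ is free over $\F_2[u]$. Moreover, the $x_i$ lift to Chern classes of equivariant line bundles whose reductions, again denoted by $x_i$, satisfy
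$$x_i(x_i+\alpha_i+\xi_it)=0\quad\text{in } H_G^4(M)$$
for some $\xi\in\F_2^m$. Here $t:=u^2$.
\end{lemma}

\begin{proof}
We work over $\F_2$. First we show that a linear form $\ell$ in the $x_j$ with $\ell(\ell+\alpha_i)=0$ in $H^4(B(A))$ lies in the span of $x_i$ and $\alpha_i$. Suppose both $\ell$ and $\ell+\alpha_i$ are non-zero, and let $j$ be the largest index occurring in either. If $x_j$ occurs in only one factor then the coefficient of $x_j$ in the product is the other factor, which is not zero. So $x_j$ occurs in both. The coefficient is then $\alpha_j+\alpha_i$, whence $j=i$. The solutions $\ell$ form a vector space which contains $x_i$. So $\ell+x_i$ is a solution not involving $x_i$, and by what we just showed it equals $0$ or $\alpha_i$.

By Lemma \ref{lift} the $x_i$ lift to equivariant Chern classes. If the factor $W$ is present, then $w_2(W)=w_2(M)+\sum_i\alpha_i$ has an equivariant lift $v$ as well. By the Leray--Hirsch theorem $H_G^*(M)$ is free over $\F_2[u]$. The class $R:=x_i(x_i+\alpha_i)\in H^4_G(M)$ restricts to zero on $M$, so
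$$R=\beta\, u\,Sq^1v+\beta'\,tv+t\ell+ct^2,$$
where $\beta,\beta',c\in\F_2$ and $\ell$ is a linear form in the $x_j$. The first two terms are absent if $M=B(A)$.

By the Cartan formula $Sq^1R=0$ and $Sq^2R=\alpha_iR$. The first equation gives $\beta=\beta'$. The second, read modulo $u^2$, gives $\beta(w_2w_3+\alpha_iw_3)=0$ in $H^5(M)$. So $\beta=\beta'=0$. Now the second equation reads $t^2\ell+t\ell^2=\alpha_i(t\ell+ct^2)$. Dividing by $t$ and restricting to $M$ we get $\ell(\ell+\alpha_i)=0$. Hence $\ell=ax_i+a'(x_i+\alpha_i)$ with $a,a'\in\F_2$, and
$$(x_i+a't)(x_i+\alpha_i+at)=c't^2$$
for some $c'\in\F_2$. Applying $Sq^2$ gives $c't^2(\alpha_i+(a+a')t)=0$. If $c'=1$ then $\alpha_i=0$ and $a=a'$, and adding $1$ to both $a$ and $a'$ changes $c'$ to $0$. So we may assume $c'=0$. Finally we replace each $x_i$ by $x_i+a't$, by tensoring the line bundle with a character of $G$.
\end{proof}

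Given $\xi,\varepsilon\in\F_2^m$ put $Z(\varepsilon):=\{i\mid\alpha_i(\varepsilon)=\xi_i\}$. We call $\varepsilon$ \emph{admissible} if $\varepsilon_i=0$ for all $i\in Z(\varepsilon)$. Equivalently, $(x,t)=(\varepsilon,1)$ solves the equations of Lemma \ref{relations}.

\begin{lemma}\label{component}
In the situation of Lemma \ref{relations} let $\varepsilon$ be admissible. Then $M^\sigma$ has a component $F$ with $\dim F\geq 2|Z(\varepsilon)|$. If $|Z(\varepsilon)|<m$ then $H^2(M;\F_2)\to H^2(F;\F_2)$ is not injective.
\end{lemma}

\begin{proof}
Write the $i$-th relation as $\lambda_i\mu_i=0$, where $\mu_i$ is a factor which vanishes at $(\varepsilon,1)$. The other factor $\lambda_i$ vanishes at $(\varepsilon,1)$ if and only if $i\in Z(\varepsilon)$. The class $\omega:=\lambda_1\cdots\lambda_m$ restricts to $x_1\cdots x_m\neq 0$ on $M$. Since $H_G^*(M)$ is free, there is a component $F$ of $M^\sigma$ with $\omega|_F\neq 0$.

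On $F$ the equivariant class $x_i$ is the sum of its ordinary restriction and $\varepsilon'_it$, for some $\varepsilon'\in\F_2^m$. A linear form in $(x,t)$ which does not vanish at $(\varepsilon',1)$ restricts to a non-zero-divisor of $H^*(F;\F_2)[u]$. As $\mu_i\omega=0$, every $\mu_i$ vanishes at $(\varepsilon',1)$. These equations are triangular, so $\varepsilon'=\varepsilon$.

Consequently the $\lambda_i$ with $i\in Z(\varepsilon)$ restrict to classes in $H^2(F;\F_2)$ with non-zero product. This gives the bound on $\dim F$. If $i\notin Z(\varepsilon)$ then $\lambda_i|_F$ is a non-zero-divisor, so $\mu_i|_F=0$. Thus one of the non-zero classes $x_i$, $x_i+\alpha_i$ vanishes on $F$.
\end{proof}

We now choose the matrix. Write $m=3T+r$ with $r\in\{1,2,3\}$ and $T\geq 4$. Divide the first $3T$ variables into consecutive blocks $(x_{s,1},x_{s,2},x_{s,3})$, $s=1,\ldots ,T$. For the variables in the blocks $4\leq s\leq T$ put
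$$\alpha_{s,j}:=(x_{s-1,1}+x_{s-1,2}+x_{s-1,3})+x_{s-2,1}+x_{s-3,j}.$$
Put $\alpha_1:=0$, and $\alpha_i:=x_{i-1}$ for all remaining indices. These forms are pairwise distinct modulo $2$. Call the resulting matrix $A_m$.

\begin{lemma}\label{count}
For the matrix $A_m$ and any $\xi\in\F_2^m$ there is an admissible $\varepsilon$ with $|Z(\varepsilon)|\geq\frac53(T-2)-2$.
\end{lemma}

\begin{proof}
Let $z_s$ be the number of elements of $Z(\varepsilon)$ in block $s$. Which indices of block $s$ belong to $Z(\varepsilon)$ depends only on the entries of $\varepsilon$ in earlier blocks. The other $3-z_s$ entries of block $s$ may be chosen freely. Changing $\varepsilon_{s,1}+\varepsilon_{s,2}+\varepsilon_{s,3}$ replaces $z_{s+1}$ by $3-z_{s+1}$. Changing only $\varepsilon_{s,1}$ replaces $z_{s+2}$ by $3-z_{s+2}$.

We define $\varepsilon$ on the blocks $s=3,\ldots ,T-1$ in turn, as follows. All entries not specified are zero.
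\begin{itemize}
\item If $z_s=0$ and $s\leq T-2$, first choose $\varepsilon_{s,1}$ so that $z_{s+2}\geq 2$ would hold if $\varepsilon$ vanished on block $s+1$.
\item If $z_s\leq 2$, use a free entry not yet chosen to achieve $z_{s+1}\geq 2$.
\end{itemize}
For indices between $3$ and $T$ we then have
$$z_s\leq 2\ \Rightarrow\ z_{s+1}\geq 2,\qquad z_s=0\ \Rightarrow\ z_{s+2}\geq 2 .$$
For the second implication note that $\varepsilon$ does vanish on block $s+1$ if $z_{s+1}=3$, and that otherwise the first implication applies.

So every $s\geq 4$ with $z_s\leq 1$ has $z_{s-1}=3$. For such $s$ form the group $\{s-1,s\}$ if $z_s=1$ or $s=T$, and the group $\{s-1,s,s+1\}$ otherwise. By the two implications these groups are disjoint. Let each remaining $s\in\{3,\ldots ,T\}$ form a group by itself. The average of $z$ over each group is at least $5/3$, with two possible exceptions. The sum over the group $\{3\}$ may fall short by at most $5/3$, and the sum over the group $\{T-1,T\}$ by at most $1/3$. The bound follows.
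\end{proof}

\begin{proof}[Proof of Theorem \ref{many theorem}]
Write $n=2m$ or $n=2m+5$. For an odd prime $p$ let $M_p$ be $B(pA_m)$ or $B(pA_m)\times W$, respectively. These manifolds have the first property. Since $300\leq n\leq 6T+11$ we have $T\geq 49$.

Suppose $M_p$ is positively curved and $\sigma$ is an isometry of order two which acts trivially on $H^2(M_p;\Z)$. The three lemmas apply because $pA_m\equiv A_m\bmod 2$. They give an admissible $\varepsilon$ and a component $F$ of the fixed point set with
$$2\dim F\geq 4|Z(\varepsilon)|\geq\frac{20T-64}3>6T+11\geq n .$$
By Theorem \ref{wilking} the inclusion of $F$ is $2$-connected, so it is injective on $H^2$. Hence $|Z(\varepsilon)|=m$ by Lemma \ref{component}, and the codimension $k$ of $F$ satisfies $0<k\leq 5$. Applying the second part of Theorem \ref{wilking} twice, we find that the rational Betti numbers $b_{10}=\binom m5$ and $b_{10+2k}=\binom m{5+k}$ of $M_p$ are equal. This is false, since $m\geq 148$.

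It remains to distinguish the $M_p$. Let $p'$ be an odd prime. If $p'=p$ then $H^2(M_p;\F_{p'})$ is spanned by the classes $x_i$, which have square zero. Now let $p'\neq p$, and let $y$ be a linear form in $x_1,\ldots ,x_{m-1}$. Then
$$(x_m+y)^2=x_m(2y-px_{m-1})+y^2 .$$
This vanishes only if $2y=px_{m-1}$ and $x_{m-1}^2=0$. But $x_{m-1}^2\neq 0$, because row $m-1$ of $pA_m$ is non-zero modulo $p'$. So the classes of square zero do not span $H^2(M_p;\F_{p'})$. Hence the manifolds $M_p$ have pairwise different homotopy types.
\end{proof}

\end{document}
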